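\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\title{\it Ribet sections and torsion values\\ in commutative group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\trdeg}{\mathrm{trdeg}}

\begin{document}
\maketitle

\noindent
Here are the background and the scope of this note.

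\medskip
i) Pink's relative Manin--Mumford conjecture (\cite{Pk}, 6.2) predicted that if a section generates a semi-abelian scheme $G/X$ and takes torsion values on a Zariski-dense set, then $\dim(G/X)\le\dim X$. Bertrand \cite{B2} refuted it with a Ribet section over a curve; see also \cite{BE}. For semi-abelian surfaces over a curve defined over $\overline\Q$, there is no other obstruction \cite{BMPZ}. For abelian schemes, the conjecture is a theorem of Gao and Habegger \cite{GH}. Gu and Huang \cite{GuH} classified the special subvarieties of the universal semi-abelian scheme and corrected the conjecture, and Nguyen-Dang \cite{ND} proved the inequality for sections lying in no proper special subvariety. A proof of the Zilber--Pink conjecture for mixed Shimura varieties, which governs the whole semi-abelian case, has been announced (\cite{OAI}, as cited in \cite{ADEF}).

\smallskip
ii) Groups with an additive part lie outside the theory of mixed Shimura varieties. They occur as generalized jacobians, in Pell's equation and in integration in elementary terms. The results known to me concern constant groups (\cite{Hi}, \cite{CMZ}) and one-parameter families (\cite{Sc}, \cite{MZ}).

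\smallskip
iii) We treat {\it all} commutative group schemes, over complex bases of {\it any} dimension. Section 1 gives the optimal replacement for Pink's inequality, and the extremal counter-examples (Theorem 1). It also shows that Ribet sections account exactly for the failure of the conjecture, as soon as the additive part has dimension $\le1$, or the abelian part is isoconstant, or $\dim X\le2$ (Theorem 2). In the remaining cases I prove this finer statement only conditionally; see Remark 1.(iii). The proofs take place on the universal vectorial extension (Section 2), and their arithmetic input is in the Appendix. Neither \cite{ND} nor \cite{OAI} is used.

\section{The largest counter-examples to relative Manin--Mumford ...}

We say that a section {\it generates} a group scheme if no proper algebraic subgroup of the geometric generic fiber contains it. Varieties are irreducible, and ``dense'' means Zariski-dense.

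\begin{Theorem}
Let $X$ be a complex variety of dimension $n\ge1$, and let $G/X$ be a smooth commutative group scheme with connected fibers. Suppose that a section $\beta$ generates $G$ and takes torsion values on a dense subset of $X$. Then
$$\dim(G/X)\le n^2+n .$$
For every $n$ this bound is attained, and up to isogeny and dominant base change, it is attained only by the examples $({\bf E}_n)$ below. If the generic fiber of $G$ is not semi-abelian, then $\dim(G/X)\le n^2-n+1$, and this is attained for every $n\ge2$.
\end{Theorem}

A subvariety of $G$ becomes a section after base change to itself, so the theorem covers subvarieties as well. We freely replace a base by a dense open subset or by a connected \'etale cover. Thus $X$ is smooth, and $G$ is an extension
$$0\to \G_m^r\times\G_a^v\to G\to A\to0$$
of an abelian scheme $A/X$ of relative dimension $g$, all of whose geometric generic endomorphisms are defined over $X$. We put $B=G/\G_a^v$, and write $s\in B(X)$, $p\in A(X)$ for the images of $\beta$. Let $X_N=\{\xi\in X: N\beta(\xi)=0\}$ and $X_{tor}=\bigcup_NX_N$. Since torsion subschemes are \'etale, $X_N$ is open and closed in $X_{NN'}$. The irreducible components of the $X_N$ are the {\it torsion components}.

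\medskip
We recall the construction of Ribet sections (\cite{JR}, \cite{B2}). Let $\cP$ be the Poincar\'e bi-extension of $A\times_X\hat A$, and let $[a]_1,[a]_2$ be the multiplications by $a$ for its two laws. The first law makes $B_q=\cP(\cdot,q)$ an extension of $A$ by $\G_m$, and the second makes $\hat B_p=\cP(p,\cdot)$ an extension of $\hat A$. Pushing $(B,s)$ out by a character $\chi\in\Z^r$ of $\G_m^r$ gives an extension $B_{q_\chi}$ and a section $s_\chi$ of $\cP(p,q_\chi)$. The map
$$\Z^r\to\hat B_p(X),\qquad\chi\mapsto s_\chi$$
is a homomorphism, and giving it is equivalent to giving $(B,s)$ above $(A,p)$.

For $f\in\Hom(A,\hat A)$ and $\varphi=f-\hat f$, there is a unique section $x\mapsto R_\varphi(x)\in\cP(x,\varphi x)$ over $A$ with $R_\varphi(0)=1$ (\cite{BE}, Prop.~3.1). By uniqueness, $R_\varphi$ is additive in $\varphi$, is compatible with pull-backs by homomorphisms, and satisfies
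\begin{equation}\label{hom}
R_\varphi(ax)=[a]_1[a]_2R_\varphi(x).
\end{equation}
If $ax=0$, this says that $[a]_1R_\varphi(x)\in\G_m$ is an $a$-th root of unity. So $R_\varphi(x)$ is torsion in $B_{\varphi x}$ whenever $x$ is torsion: this is Bertrand's {\it lifting property}.

Let $\Hom^-$ be the space of antisymmetric elements of $\Hom(A,\hat A)\otimes\Q$. By linearity, the $R_\varphi(p)$ with $\varphi\in\Hom^-$ form a subspace $\cR$ of $\hat B_p(X)\otimes\Q$. We call $\chi$ a {\it Ribet character} if $s_\chi\in\cR$. These characters form a direct summand of $\Z^r$, whose rank $\rho$ is the {\it Ribet rank} of $\beta$. Theorem 1 rests on the following statement.

\begin{Theorem}
Suppose that $\beta$ generates $G$ and that $X_{tor}$ is dense. Then $v\le g$, and
\begin{equation}\label{weak}
\dim X\ \ge\ g+r-\rho+\min(v,1).
\end{equation}
Moreover, the inequality
\begin{equation}\label{strong}
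\dim X\ \ge\ \dim(G/X)-\rho
\end{equation}
holds under each of the following hypotheses:

(a) $v\le1$ (this is automatic if $\dim X\le2$ or $g\le1$);

(b) $A$ is isoconstant;

(c) the data are defined over $\overline\Q$, and the stable Faltings height $h_F(A_\xi)$ is bounded on some dense set of algebraic points $\xi$ at which the section is torsion;

(d) the order of a rational torsion point on an abelian variety of dimension $\le g$ over a number field of degree $D$ is bounded by a polynomial in $D$ (as is conjectured).
\end{Theorem}

\begin{Corollary}
Suppose that $\beta$ generates $G$, and that (a) or (b) holds. Then the torsion components of codimension $<\dim(G/X)-\rho$ are not dense. If no fiber of $G$ maps onto $\G_a$, then $X_{tor}$ is dense if and only if there is a torsion component of codimension exactly $\dim(G/X)-\rho$.
\end{Corollary}

Both are proved in \S2. Granting Theorem 2, we now prove Theorem 1.

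\smallskip\noindent
$\bullet$ {\it The size of $\Hom^-$.} On a very general fiber, a polarization identifies $\Hom^-\otimes\R$ with the anti-hermitian part of $\End(A)\otimes\R\subset M_g(\C)$. Hence $\dim\Hom^-\le g^2$, with equality if $A$ is isogenous to $E^g$ for a CM elliptic curve $E$. Conversely, equality forces $\End(A)\otimes\R=M_g(\C)$. Then the centre $F$ of $\End(A)\otimes\Q$ is imaginary quadratic, $\End(A)\otimes\Q=\End_FH_1(A,\Q)=M_g(F)$, and $A$ is of this type.

Suppose that $A$ is not isoconstant. Its Kodaira--Spencer class along a general tangent vector is a complex quadratic form in $g$ variables, of some rank $l\ge1$. Endomorphisms are horizontal, so $\Hom^-\otimes\R$ lies in the stabilizer of this form in $\mathfrak u(g)$. Therefore
$$\dim\Hom^-\le l(l-1)/2+(g-l)^2\le g^2-g .$$

\noindent
$\bullet$ {\it The bounds.} Since $s$ generates $B$, no $s_\chi$ with $\chi\ne0$ is torsion in $\hat B_p(X)$. So $\rho\le\dim\Hom^-$. If $v=0$, then (\ref{weak}) gives $g\le n$ and $\dim(G/X)\le n+\rho\le n+n^2$. If $v\ge1$, it gives $g\le n-1$. In this case $\dim(G/X)\le n+\rho\le n+g^2$ by (\ref{strong}) when $A$ is isoconstant, and $\dim(G/X)\le n+\rho+v-1<n+g^2$ by (\ref{weak}) otherwise. Both are at most $n^2-n+1$.

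\smallskip\noindent
$\bullet$ {\it The examples.} Let $E$ be a CM elliptic curve, $X=E^n$, $A=E^n\times X$, and let $p$ be the tautological section. Choose a basis $\varphi_1,\dots,\varphi_{n^2}$ of $\Hom^-$ made of elements $f-\hat f$, and set
$$({\bf E}_n)\qquad G=B_{\varphi_1p}\times_A\dots\times_AB_{\varphi_{n^2}p},\qquad
\beta=\big(R_{\varphi_1}(p),\dots,R_{\varphi_{n^2}}(p)\big).$$
Then $\dim(G/X)=n^2+n$, and $\beta$ is torsion at every torsion point of $X$. A subgroup containing $\beta$ maps onto $A$. If it were proper, some $\chi\neq0$ would kill its intersection with the torus, and then $q_\chi=0$. This is impossible, as the $\varphi_ip$ are linearly independent. So $\beta$ generates $G$.

For the second bound, take for $X$ a non-split extension $G_0$ of $E^{n-1}$ by $\G_a$. Its torsion points are dense. Form the fibered product over $E^{n-1}$ of the constant group $G_0$, with its tautological section, and of the pull-back of $({\bf E}_{n-1})$. It has dimension $n+(n-1)^2$. The section generates, because a subgroup of $\G_m^r\times\G_a$ mapping onto both factors is the whole group.

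\smallskip\noindent
$\bullet$ {\it The case of equality.} If $\dim(G/X)=n^2+n$, then $v=0$, $g=n$ and $r=\rho=n^2$. So $A$ is isogenous to $E^n$, and the $s_\chi$ span $\cR$. The map $p:X\to E^n$ is dominant, by (\ref{weak}) applied to its image. Hence $(G,\beta)$ is the pull-back of $({\bf E}_n)$ under $p$, up to isogeny.

\bigskip\noindent
{\bf Remark 1} : i) $({\bf E}_1)$ is the example of \cite{B2}. It is thus the only counter-example over a complex curve, among all commutative group schemes. The examples $({\bf E}_n)$ are Ribet multi-sections in the sense of \cite{GuH}.

\smallskip
ii) For $v=0$, Theorem 2 and its Corollary are close to the results of \cite{ND}. The hypothesis made there is stronger than $\rho=0$: it excludes, for instance, the case where $q_\chi$ is the image of $p$ under a polarization. The main novelty here is the case $v\ge1$.

\smallskip
iii) In view of (d), one expects (\ref{strong}) to hold with no hypothesis. I have not proved this. The first case left open is $g=v=2$, $r=0$, $\dim X=3$. The only missing ingredient is a lower bound for Galois orbits.

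\section{... and why there are no larger ones.}

Let $B$ be an extension of an abelian scheme $A$ by $\G_m^r$, now over a smooth variety $Y$. Let $\tilde B=B\times_A\tilde A$ be its universal vectorial extension. The kernel $\omega$ of $\tilde B\to B$ has rank $g$, so $\tilde B$ has relative dimension $m=2g+r$. A {\it datum} is a triple $(Y,B,\tilde s)$, where $\tilde s=(s,\tilde p)\in\tilde B(Y)$. Its {\it torsion points} are the points of $Y$ at which $\tilde s$ is torsion. It is {\it free} if $p$ generates $A$ and $\rho=0$. Freeness passes to quotients of $B$ by connected subgroups.

Let $k_0\subset\C$ be a finitely generated field of definition, which we allow to grow by finite extensions. Let $k$ be its algebraic closure (in case (c), $k=\overline\Q$), and let $\tilde K$ be an algebraic closure of $k(Y)$. There is a smallest algebraically closed extension $K$ of $k$ over which the generic fiber of $(B,s)$ can be defined. Indeed, after the choice of a polarization and a level structure, $(B,s)$ is a point of a fine moduli space, namely a fibered power of the universal Poincar\'e torsor, and $K$ is the algebraic closure of its residue field. We put
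$$d=\trdeg(K/k).$$
This is the dimension of the image of $Y$ in the moduli space.

\begin{Theorem}
Let $(Y,B,\tilde s)$ be a free datum whose torsion points are dense. Assume that $d\le g+r$, or that one of the hypotheses (b), (c), (d) holds. Then $\dim Y\ge2g+r$.
\end{Theorem}

\noindent
{\it Theorem 3 implies Theorem 2.} Consider the canonical homomorphism $u:\tilde B\to G$ over $B$. Its generic cokernel is a vector group. The image of $\beta$ there vanishes on $X_{tor}$, hence identically, so the cokernel is zero. Thus $u$ is onto, its kernel is a vector group of rank $g-v$, and it is bijective on torsion points.

Choose a complement to the Ribet characters in $\Z^r$, and pass to the corresponding quotient of $G$. This replaces $(r,\rho)$ by $(r-\rho,0)$, and by the lifting property it does not change the torsion components. So we may assume that $\rho=0$. Lift the torsion values of $\beta$ to torsion points of $\tilde B$; in case (c), lift only the given ones. Let $Y$ be an irreducible component of their closure which dominates $X$. Since $Y\subset u^{-1}(\beta(X))$, its smooth part carries a free datum with
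$$d\le\dim X,\qquad \dim Y\le\dim X+g-v .$$
Theorem 3 therefore gives (\ref{strong}) in cases (b), (c), (d), and also when $\dim X\le g+r$. This last assertion implies (\ref{weak}), which contains case (a). \qed

\medskip\noindent
{\it Proof of the Corollary.} Again we may assume $\rho=0$. Put $n=\dim X$ and $c=\dim(G/X)$. Every torsion component has codimension $\le c$. Suppose that those of codimension $<c$ are dense; then $n\ge c$ by Theorem 2. Taking $X$ affine, we find a linear map $X\to\A^{n-c+1}$ which is dominant on each of these countably many components. They meet its geometric generic fiber in a dense set. A component of this fiber can be viewed as a complex variety of dimension $c-1$, over which $\beta$ still generates, with $\rho=0$. This contradicts Theorem 2, and proves the first assertion and the ``only if'' part.

For the converse we use the Betti map $b$ defined just below, on the smooth variety $u^{-1}(\beta(X))$. A torsion component of codimension $c$ gives a fiber of $b$ of codimension $m$, above a rational point. Let $X'\subsetneq X$ be closed. Choose a germ of $m$-dimensional submanifold which meets this fiber in one point and does not lie above $X'$. On it, $b$ is finite and open, and maps the part above $X'$ to a proper analytic germ. Such a germ cannot contain all the nearby rational points. So $X_{tor}\not\subset X'$. \qed

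\bigskip
The proof of Theorem 3 follows the Pila--Zannier method, as in \cite{BMPZ} and \cite{GH}, but with complex Betti coordinates.

\medskip\noindent
{\bf The Betti map.} Let $\Lambda$ be the local system $H_1(B_\xi,\Z)$, of rank $m$. We use the following standard facts (\cite{D2}, 10.1; \cite{BP}, Appendix). On each fiber, $\Lie\tilde B=\Lambda_\C$, $\tilde B(\C)=\Lambda_\C/\Lambda$ and $\omega\cap\Lambda_\R=0$. The Gauss--Manin connection $\nabla$ on $\Lie\tilde B$ and the form $\eta=\nabla\log\tilde s$ are algebraic over $k$. The coordinates of $\log\tilde s$ in a local basis of $\Lambda$ define a multivalued {\it holomorphic} map
$$b:Y\to\C^m,$$
and the torsion points are those where $b\in\Q^m$.

Let $\mathcal F\to Y$ be the bundle of pairs formed by a basis of $\Lie\tilde B$ and a vector. It is principal under the affine group. It carries a flat algebraic connection, one of whose leaves is given by a basis of $\Lambda$ and $\log\tilde s$. On this leaf, $b$ is the restriction of the equivariant algebraic map ${\bf b}:\mathcal F\to\A^m$ which expresses the vector in the basis. The monodromy is that of the Betti realization of the one-motive $[\Z\to B]$, $1\mapsto s$. The connection is an iterated extension of trivial ones and of the Gauss--Manin connection of $A$, so it is regular singular, with quasi-unipotent local monodromy. Its Galois group is therefore the Zariski closure $\Gamma$ of the monodromy, which we may assume connected.

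A {\it modification} of a datum keeps $(A,\tilde p)$ and changes the $s_\chi$ by elements of $\cR$, in $\hat B_p(Y)\otimes\Q$. It preserves freeness and the fields $K$ and $K(\tilde s)$.

\begin{Lemma}
The toric Betti coordinate of a Ribet section is a polynomial, with rational coefficients, in the Betti coordinates $\bar b$ of $\tilde p$. Hence a modification changes $b$ by an automorphism of $\A^m_\Q$, and preserves the torsion points.
\end{Lemma}

\begin{proof}
It suffices to treat the section $(R_\varphi(x),\tilde x)$ over the base $\tilde A$, uniformized locally over $Y$ by $(\xi,\bar b)$, $\bar b\in\C^{2g}$. Trivialize the period lattice of $B_{\varphi x}$ by its splitting at $\bar b=0$. Let $c(\xi,\bar b)$ be the toric coordinate, with $c(\xi,0)=0$. The isogeny $[2]_1[2]_2$ acts by $4$ on the toric periods and by $2$ on the others. So (\ref{hom}) gives $c(\xi,2\bar b)=4c(\xi,\bar b)$, and the entire function $c(\xi,\cdot)$ is a quadratic form. By the lifting property its coefficients are rational, hence independent of $\xi$.

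A modified datum is isogenous to a quotient of the fibered product of the original one with some Ribet sections. So its Betti coordinates are polynomials over $\Q$ in $b$. The converse holds by symmetry.
\end{proof}

\noindent
{\bf Functional transcendence.} In the next two lemmas, $(S,B,\tilde s)$ is a datum, and $Z\subset\C^m$ is the Zariski closure of the image of $b$. By analytic continuation, $Z$ is stable under $\Gamma$. An {\it arc} is a non-constant holomorphic map from a disc.

\begin{Lemma}
Let $\gamma$ be an arc which is dense in $S$, and along which $b$ stays in an algebraic set of dimension $\le j$. Then $\dim S\ge\dim Z+1-j$.
\end{Lemma}

\begin{proof}
Let $P\subset\mathcal F$ be the Zariski closure of our leaf. It is a principal $\Gamma$-bundle, and ${\bf b}:P\to Z$ is dominant. The locus where the local fiber dimension of $\bf b$ jumps is closed and $\Gamma$-stable, so we remove it by shrinking $S$ and $\gamma$. The lift of $\gamma$ to the leaf then lies in a subvariety $Q$ with
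$$\dim Q\le\dim S+\dim\Gamma-\dim Z+j .$$
The radical of $\Gamma$ is unipotent \cite{An}, so $\Gamma$ is sparse (\cite{Ch}, Lemma 3.3). For such groups, the Ax--Schanuel theorem of \cite{BCFN} (Theorem A) states that a component $\mathcal V$ of the intersection of $Q$ with a leaf projects into a proper subvariety of $S$ whenever $\dim Q<\dim\mathcal V+\dim\Gamma$. As $\gamma$ is dense, we get $\dim Q\ge1+\dim\Gamma$.
\end{proof}

\begin{Lemma}
Assume that $p$ generates $A$. After a modification, $B$ has a connected subgroup $B_1$ such that the quotient $(B',s')$ of $(B,s)$ by $B_1$ is isoconstant, and such that $Z$ is stable under translation by $H_1(B_1,\C)$.
\end{Lemma}

\begin{proof}
For a one-motive over $S$, let $\fg$ and $\fm$ be the Lie algebras of its monodromy and Mumford--Tate groups at a very general point. By Andr\'e's normality theorem (\cite{An}, Theorem 1), $\fg$ is an ideal of $\fm$. Both are mixed Hodge structures. By strictness, passing to a subquotient of the one-motive induces surjections on each step $W_i$ of their weight filtrations.

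\smallskip
(i) Let $C$ be an abelian scheme generated by a section $x$, and let $C/C_1$ be the largest quotient on which $(C,x)$ is isoconstant. Then, for $[\Z\to C]$,
$$W_{-1}\fm=H_1(C,\Q),\qquad W_{-1}\fg=H_1(C_1,\Q).$$
This is in \cite{An}; we recall why. Each left-hand side is a monodromy-stable Hodge substructure, so it comes from an abelian subscheme $C_0$. On $C/C_0$ the group is reductive, and the weight filtration splits equivariantly. For $\fm$, this means that $x$ is torsion modulo $C_0$, so $C_0=C$. For $\fg$, the theorem of the fixed part shows that a multiple of $x$ is a constant section of the constant part of $C/C_0$. Since $x$ generates, $C_1\subset C_0$. The reverse inclusion is clear.

\smallskip
(ii) Call $\sigma\in\hat B_p(S)$ {\it deficient} if $W_{-2}\fg=0$ for the one-motive of toric rank one which it defines. For any $(B,s)$ above $(A,p)$, the space $W_{-2}\fg$ lies in $H_1(\G_m^r,\Q)$ and acts on $\C^m$ by translations, and $s_\chi$ is deficient exactly when $\chi$ kills it. So deficiency is a $\Q$-linear condition.

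Let $A'=A/A_1$ be the largest quotient on which $(A,p)$ is isoconstant. We may assume $(A',p')$ constant, so that $\hat B_{p'}\subset\hat B_p$ is a constant group. Its constant sections are deficient. So are the Ribet sections, since by Lemma 1 their $Z$ lies in a graph. We claim that, conversely, {\it in $\hat B_p(S)\otimes\Q$, every deficient $\sigma$ is the sum of an element of $\cR$ and a constant section of $\hat B_{p'}$.}

We work up to isogeny. Let $q\in\hat A(S)$ be the image of $\sigma$, and let $C\subset A\times\hat A$ be generated by $(p,q)$, with projections $a:C\to A$ and $e:C\to\hat A$. By (i), the graded pieces of weight $-1$ of $\fm$ and $\fg$ are $H_1(C,\Q)$ and $H_1(C_1,\Q)$, and $a(C_1)=A_1$. The bracket of two such elements $y,y'$ is $\pm(\langle ay,ey'\rangle-\langle ay',ey\rangle)$. This is the alternating form attached to $\hat ae+\hat ea$. Since $[W_{-1}\fg,W_{-1}\fm]\subset W_{-2}\fg=0$, we get
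\begin{equation}\label{iso}
(\hat ae+\hat ea)|_{C_1}=0 .
\end{equation}
As $a$ is onto, $\hat a$ is injective. So (\ref{iso}) shows that $e$ vanishes on $C_1\cap\ker a$, and $a$ identifies $C_1$ with $A_1$. Write $A=A_1\times A'$ and $C=A_1\times C'$, where $C'=a^{-1}(A')$. Then $a=\mathrm{diag}(1,a')$ and $e=(e_{ij})$, and (\ref{iso}) reads $\hat e_{11}=-e_{11}$, $e_{12}=-\hat e_{21}a'$. Hence
$$\varphi=\begin{pmatrix}e_{11}&-\hat e_{21}\\ e_{21}&0\end{pmatrix}\in\Hom^-,\qquad
e-\varphi a=\begin{pmatrix}0&0\\0&e_{22}\end{pmatrix}.$$
Thus $q-\varphi p$ is a constant section of $\hat A'$. Lift it to a constant section $\sigma_0$ of $\hat B_{p'}$. Then $\sigma-R_\varphi(p)-\sigma_0$ is a deficient section of $\G_m$, that is, a unit with a single-valued logarithm. It is therefore constant, and the claim follows.

\smallskip
(iii) Return to $(B,s)$, and let $T_1\subset\G_m^r$ be the subtorus with $H_1(T_1,\Q)=W_{-2}\fg$. By (ii), modifications do not change $T_1$, and after one of them, $s_\chi$ is a constant section of $\hat B_{p'}$ for all $\chi$ trivial on $T_1$. These sections define a constant quotient $(B',s')$, whose kernel $B_1$ is an extension of $A_1$ by $T_1$. The group $W_{-1}\Gamma$ preserves each coset of $H_1(B_1,\C)$. It contains the translations by $H_1(T_1,\C)$, and it induces on $H_1(A,\C)$ all translations by $H_1(A_1,\C)$. So it is transitive on each coset.
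\end{proof}

\noindent
{\bf Descent.} Call a datum {\it minimal} if $\tilde K$ is algebraic over $K(\tilde s)$. After a cover, every datum is the pull-back of a minimal one by a dominant map. To see this, choose a variety $X$ carrying $(B,s)$ with $\overline{k(X)}=K$, let $X^+\subset\tilde B$ be the inverse image of $s(X)$, and replace $Y$ by its image in $X^+$. This preserves the density of torsion points. A minimal datum satisfies
\begin{equation}\label{min}
\dim Y\le d+g .
\end{equation}

\begin{Lemma}
Let $(Y,B,\tilde s)$ be minimal, with $p$ generating $A$, and let $j\in\{0,1\}$, $\delta\ge1$. Suppose given a family of arcs, not all contained in one proper closed $k$-subset of $Y$, along each of which:

if $j=0$, $b$ is constant;

if $j=1$, $b$ stays on an algebraic curve of degree $\le\delta$, and $\eta$ does not stay in $\omega$.

\noindent
Then, after a modification, $B$ has a connected subgroup $B_1\neq0$, of abelian and toric ranks $g_1,r_1$, such that the minimal datum $(Y',B',\tilde s')$ attached to $B'=B/B_1$ satisfies
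$$\dim Y-\dim Y'\ge2g_1+r_1+1-j,\qquad d-d'\ge g_1+r_1+1-j .$$
\end{Lemma}

\begin{proof}
We first construct one such arc through a $k$-generic point. Let $\mathcal C$ be a $k$-scheme of finite type parametrizing the points ($j=0$), or the curves of degree $\le\delta$ ($j=1$), of $\A^m$. Lift each arc to $\mathcal F\times\mathcal C$, using our leaf in the first factor and the relevant constant in the second. Choose a closed $k$-subset $\Sigma$, minimal with the property that the arcs whose lifts lie in $\Sigma$ are $k$-dense in $Y$. Then $\Sigma$ is irreducible and dominates $Y$, and these lifts are $k$-dense in it. In particular, at every point of $\Sigma$, $\bf b$ lies on the set parametrized by the second factor.

On a smooth dense open subset of $\Sigma$, the tangent vectors to $\Sigma$ which are horizontal in $\mathcal F$ and zero in $\mathcal C$ form a vector bundle $\mathcal E$. Consider the linear map from $\mathcal E$ to $TY$ if $j=0$, or to $\Lie\tilde B/\omega$, through $\eta$, if $j=1$. Some lifted arc meets this open subset, so the map is not zero. Hence it is non-zero at a $k$-generic complex point of $\Sigma$. Integrate a suitable local section of $\mathcal E$ from that point, and project to $Y$. We obtain an arc $\gamma$ through a $k$-generic point. Two horizontal lifts of $\gamma$ differ by a constant affine transformation, so $b\circ\gamma$ stays in an algebraic set of dimension $\le j$. If $j=1$, then $\eta$ does not stay in $\omega$ along $\gamma$.

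Let $S$ be the smooth part of the complex Zariski closure of $\gamma$, and $\Omega=\overline{\C(S)}$. Then $\tilde K$ embeds in $\Omega$, and $\Omega$ is algebraic over $\C\tilde K$. Subgroups and homomorphisms of semi-abelian varieties do not change under extension of algebraically closed fields. So $p$ generates $A$ over $S$, and the modification and the subgroup $B_1$ given by Lemma 3 are defined over $\tilde K$. By Lemma 1, the modified $b\circ\gamma$ still stays in a set of dimension $\le j$.

Since $(B',s')$ is constant over $S$, its smallest field of definition $K'$ lies in $K\cap\C$. Moreover, up to constants, both $\tilde s'$ and its Betti map are given on $S$ by the same map to the vector space $\omega'$. So Lemma 3 gives $\dim Z=2g_1+r_1+\trdeg(\C(\tilde s')/\C)$. By Lemma 2,
$$\dim Y-\dim Y'=\trdeg\big(\tilde K/K'(\tilde s')\big)\ge\trdeg\big(\Omega/\C(\tilde s')\big)\ge2g_1+r_1+1-j .$$
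On the other hand, $\tilde s$ lies in a $g_1$-dimensional affine space defined over $K(\tilde s')$. By minimality, the left-hand side is thus at most $g_1+d-d'$. This is the second inequality.

Finally, suppose that $B_1=0$. Then $d'=d$, which forces $j=1$. But now $(B,s)$ is isoconstant over $S$, before the modification as well as after it. So $\eta$ takes its values in $\omega$ on $S$, a contradiction.
\end{proof}

\noindent
{\bf Counting.} Say that a datum has {\it large orbits} if, on a dense open $k_0$-subset of $Y$, there are finitely many torsion points $\xi$ of each order $N$, and they satisfy $[k_0(\xi):k_0]\gg N^\epsilon$ for some fixed $\epsilon>0$.

\begin{Lemma}
If $\dim Y\ge1$, the torsion points are dense, and the datum has large orbits, then there is a family of arcs as in Lemma 4, with $j=1$.
\end{Lemma}

\begin{proof}
Definability refers to the o-minimal structure $\R_{\rm an,exp}$. We need the Pila--Wilkie theorem with a bound on degrees: {\it there is $\delta=\delta(m,\epsilon)$ such that, in a bounded definable family of subsets of $\R^m$, the members containing no arc of a real algebraic curve of degree $\le\delta$ have $O(N^\epsilon)$ rational points of height $\le N$, uniformly.} Here is why $\delta$ does not depend on the family. The main lemma of \cite{PW} (\S6) says that in a bounded definable family of subsets of $\R^{l+1}$ of dimension $\le l$, these points lie on $O(N^\epsilon)$ hypersurfaces of degree bounded in terms of $l$ and $\epsilon$. We argue by induction on the dimension $l<m$ of the member, the case $l=0$ being uniform finiteness. Applying the main lemma to all projections onto $l+1$ coordinates, we cover the points by $O(N^{\epsilon/2})$ algebraic sets $Q$ of dimension $\le l$ and of degree bounded in terms of $m,\epsilon$. If the member met such a $Q$ in dimension $l$, it would contain an arc of a linear section of $Q$. So the intersections have smaller dimension, and the induction applies to them with $\epsilon/2$.

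Next, the horizontal sections of a regular singular connection with quasi-unipotent local monodromy are definable on finitely many sets covering the base. This follows from their local form along a normal crossings boundary \cite{D1}. We apply it over $Y$, and over the total space $\tilde B$ with its tautological section. We get a definable, possibly discontinuous, choice of a basis of $\Lambda$ and of a logarithm $\mathrm{Log}:\tilde B(\C)\to\C^m$ in that basis. The function $\mathrm{Log}(2z)-2\,\mathrm{Log}(z)$ is definable with values in $\Z^m$, so it is bounded, say by $M$. A torsion point $z$ has a finite orbit under doubling. Taking the maximum over this orbit gives $|\mathrm{Log}\,z|\le M$.

Let $Y^\circ$ be any sufficiently small dense open $k_0$-subset. Let $\mathcal S$ be the set of real points of norm $\le M$ in the image of $Y^\circ(\C)$ under $b=\mathrm{Log}\,\tilde s$. The fibers of $b$ above rational points are finite, hence of bounded size. So for arbitrarily large $N$, the conjugates of a torsion point of order $N$ give $\gg N^\epsilon$ rational points of height $\ll N$ in $\mathcal S$. Thus $\mathcal S$ contains an arc of a real algebraic curve of degree $\le\delta(m,\epsilon/2)$. By definable choice, a piece of it lifts to a real analytic path in $Y^\circ$, along which our choices are continuous. Extend this path to a holomorphic arc. Along it, $b$ stays on the complex curve. At real parameters, the derivative of $b$ is real and not always zero, so $\eta$ does not stay in $\omega$. As $\delta$ does not depend on $Y^\circ$, the lemma follows.
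\end{proof}

\noindent
{\bf Proof of Theorem 3.} We argue by induction on $\dim B$, the case $B=0$ being empty. We may assume the datum minimal, with $Y\subset X^+$. A free datum with $B\ne0$ is not identically torsion, so $\dim Y\ge1$.

It suffices to check the hypothesis of Lemma 4 for one value of $j$. Indeed, the resulting datum $(Y',B',\tilde s')$ is free, and its torsion points are dense. It inherits the hypothesis $d\le g+r$ by the second inequality of Lemma 4. It clearly inherits (b) and (d). It inherits (c), because $A$ and $A_1\times A'$ are related by a fixed isogeny and $h_F$ is bounded from below. So $\dim Y'\ge2g'+r'$, and the first inequality of Lemma 4 concludes.

To prove that orbits are large, we need only bound the order $N_A$ of $p(\xi)$ by a polynomial in $[k_0(\xi):k_0]$. For if $\tilde s(\xi)$ has order $N$, then $N_As(\xi)\in\G_m^r$, so $k_0(\xi)$ contains a root of unity of order $N/N_A$. We will use the following theorem (\cite{GR}; see also \cite{GH}, \S4).

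\smallskip\noindent
({\bf T}) {\it On an abelian variety of dimension $g$ over a number field of degree $D$, a rational torsion point has order at most $(2D\max(1,h_F))^{c(g)}$.}

\medskip
{\it Cases (b), (c), (d).} If the torsion components of $Y$ of positive dimension are dense, Lemma 4 applies with $j=0$. Otherwise, on a dense open subset, the torsion points of each order are finite in number, hence algebraic over $k_0$. In case (c), ({\bf T}) bounds $N_A$ directly. In case (d), specialize $k_0(\xi)$ to a number field of degree $\ll[k_0(\xi):k_0]$, at a place of good reduction; this preserves $N_A$. In case (b), one specialization of $k_0$ serves for all $\xi$, and we apply ({\bf T}) to the resulting fixed abelian variety. So Lemma 5 applies.

\medskip
{\it The case $d\le g+r$.} By the theorem of Gao and Habegger (\cite{GH}, Theorem 1.1), a section which generates an abelian scheme of relative dimension $g$, and has dense torsion values, has a base of dimension $\ge g$. So $d\ge g$, and then $d\ge1$ by (\ref{min}). Let $(B^*,s^*)$ be a quotient of $(B,s)$ by a subtorus, of toric rank $r^*=d-g$. Its invariant $d^*$ is at most $d=g+r^*$. If $B^*\ne B$, the induction hypothesis and (\ref{min}) give $d^*\ge g+r^*$. So $d^*=d$ in any case, and $K$ is also the smallest field of definition of $(B^*,s^*)$.

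We claim that the torsion components of $s^*$ of positive dimension are not dense in $X$. Otherwise, lift them to torsion subvarieties of $\tilde B^*$, and take a component of their closure which dominates $X$. It carries a minimal free datum with dense torsion points, to which Lemma 4 applies with $j=0$. We get a proper quotient with $d'<g'+r'$. This contradicts the induction hypothesis and (\ref{min}).

After shrinking $X$, the section $s^*$ therefore satisfies the hypotheses of Theorem 4 below, which bounds $N_A$. Since at most one torsion point of $Y$ lies above each point of $X$, the datum has large orbits, and Lemma 5 applies. \qed

\bigskip\noindent
{\bf Remark 2} : i) The bracket computation in Lemma 3 goes back to Bertrand's study of deficient one-motives \cite{B1}. It is combined with normality in a similar way in \cite{ND}, and (\ref{iso}) is a partial form of the Ribet property of \cite{GuH}. The first step of Lemma 4 plays the role of the degeneracy loci in \cite{GH}, and is in the spirit of \cite{BU}.

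\smallskip
ii) When $\dim X=g+r$ and $(B,s)$ is free with dense torsion values, Theorem 3 says that these values lift to a dense subset of $X^+$. Their additive coordinates thus satisfy no algebraic relation over $X$, linear or not.

\section{Appendix: heights and Galois orbits}

We keep the notation $B$, $s$, $p$, $X_N$, $m=2g+r$, with $G=B$, over a finitely generated field $k_0\subset\C$.

\begin{Theorem}
Assume that $n=\dim X=g+r\ge1$, that each $X_N$ is finite, and that $X_{tor}$ is dense. Then there are $\epsilon>0$ and a dense open subset of $X$ on which $[k_0(\xi):k_0]\gg N^\epsilon$ whenever $s(\xi)$ has order $N$.
\end{Theorem}

We prove a height bound by Siu's inequality, following \cite{DGH}, and then specialize. For related height arguments on semi-abelian varieties, see \cite{Ku}, \cite{HLY} and \cite{ND}.

Write $k_0$ as a finite extension of $\Q(t_1,\dots,t_e)$. Spread the data out over an affine $\Q$-variety $\cX$ of dimension $n+e$, with a map $t:\cX\to\A^e$ whose generic fiber is $X$. Fix a closed affine embedding of $\cX$, with the $t_i$ among the coordinates. For $\xi\in\cX(\overline\Q)$, let $h_\cX(\xi)$ be $1$ plus its Weil height.

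\medskip\noindent
{\it Canonical heights.} Let $\cL$ be a symmetric rigidified line bundle on $A$, whose sections $\theta=(\theta_0,\dots,\theta_\nu)$ embed $A$ in $\PP^\nu_\cX$. After a cover and a shrinking, the extension classes of $B$ are $\phi_\cL(y_i)$ with $y_i\in A(\cX)$, and $\theta_0$ vanishes nowhere on the sections $0,y_1,\dots,y_r$. A point $z\in B$ above $x\in A$ then consists of non-zero elements $z_i\in\cL(x+y_i)\otimes\cL(x)^{-1}\otimes\cL(y_i)^{-1}$. The map
$$\Psi(z)=\Big(\theta(x):\frac{\theta(x+y_1)}{z_1\theta_0(y_1)}:\dots:\frac{\theta(x+y_r)}{z_r\theta_0(y_r)}\Big)$$
to a projective space is injective on each fiber of $B$.

At a place $w$, give $\cL$ its canonical metric on the fibers, and put $\mu_w(x)=\log\max_i\|\theta_i(x)\|_w$. The families $\theta_i(2x)$ and $\theta_i(x)^4$ generate the same line bundle on $A$, which is projective over $\cX$. So, by the Nullstellensatz,
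$$|\mu_w(2x)-4\mu_w(x)|\le c_w+c\log^+|\xi|_w\qquad(x\in A_\xi),$$
with $c_w=0$ for almost all $w$. As $\mu_w$ is bounded on $A_\xi$, the same bound holds for $|\mu_w(x)|$. The isomorphism of the cube is an isometry, so $\log\|z_i\|_w$ is additive in $z$. Let $\ell(z)$ be the normalized sum over $w$ of $\max(0,-\log\|z_1\|_w,\dots,-\log\|z_r\|_w)$. Then $\ell(az)=a\ell(z)$ for integers $a\ge0$. Summing over the places, we find, uniformly in $\xi$ and $z$,
\begin{equation}\label{can}
h(\theta(x))=\hat h(x)+O(h_\cX(\xi)),\qquad h(\Psi(z))=\hat h(x)+\ell(z)+O(h_\cX(\xi)),
\end{equation}
where $\hat h$ is the N\'eron--Tate height.

\medskip\noindent
{\it Intersection numbers.} For $a\ge1$, let $H$, $F$, $\Theta_a$, $L_a$ be the pull-backs of $\mathcal O(1)$ under the embedding of $\cX$, and under $t$, $\theta(ap)$, $\Psi(as)$. They are base-point free on the closure of the graph of these maps. Write $D\preceq D'$ if $h_D\le h_{D'}+O(1)$ on a dense open set. Replacing a factor $D$ by $D'$ then cannot decrease an intersection number with nef divisors: by continuity these may be taken ample, and we restrict to a general complete intersection curve. Including $F^e$ among the factors, we get the same rule on the generic fiber of $t$. From now on, $c$ denotes a large integer independent of $a$. By (\ref{can}),
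\begin{equation}\label{comp}
\Theta_a\preceq ca^2H,\qquad L_a\preceq\Theta_a+caH .
\end{equation}

We compute on the generic fiber of $t$. First, we claim that
\begin{equation}\label{theta}
\Theta_a^i\cdot H^{n-i}\ll a^{2\min(i,g)} .
\end{equation}
The bound $a^{2i}$ follows from (\ref{comp}). For the other one, consider on the total space of $A$ the very ample divisor $J=\theta^*\mathcal O(1)+H$, and put $J_a=[a]^*J$. By (\ref{can}), $J\preceq cJ_a$. The image $p(X)$ is a component of an intersection of $g$ fixed hypersurfaces, and $[a]$ has degree $a^{2g}$. So
$$(\Theta_a+H)^n=J_a^n\cdot p(X)\ll J_a^n\cdot J^g\ll J_a^{n+g}=a^{2g}J^{n+g},$$
which proves (\ref{theta}). Put $M_a=L_a+H$. From (\ref{comp}) and (\ref{theta}) we get
\begin{equation}\label{up}
M_a^{n-1}\cdot H\ll\max_i a^{2\min(i,g)+n-1-i}\le a^{m-1}.
\end{equation}

In the other direction, $X^+$ has dimension $n+g=m$, and a torsion point of $X^+$ is isolated in its fiber under the Betti map. So $b$ is open at this point, and its image contains an open subset of $\R^m$. Hence $X_a$ has $\gg a^m$ points for large $a$. Now $X_a$ is defined by $\Psi(as)=\Psi(0)$, that is, by sections of $L_a+cH$. B\'ezout's inequality gives
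\begin{equation}\label{low}
M_a^n\gg a^m .
\end{equation}

\medskip\noindent
{\it The height bound.} By (\ref{can}), there is an integer $c_1$ such that $h(\Psi(z))\le c_1h_\cX(\xi)$ for all torsion points $z\in B_\xi$. Put $\lambda=c_1+2$. By (\ref{up}) and (\ref{low}), we can fix $a$ with $M_a^n>n\lambda\, M_a^{n-1}\cdot H$. Siu's theorem (\cite{La}, 2.2.15) then says that $M_a-\lambda H$ is big on the generic fiber. So for some $\lambda'$, a multiple of $M_a-\lambda H+\lambda'F$ has a non-zero section on the total space. On a dense open subset $\cX^\circ$, this gives
$$(\lambda-1)\,h_\cX(\xi)\le h(\Psi(as(\xi)))+\lambda'h(t(\xi))+O(1).$$
Therefore
\begin{equation}\label{ht}
h_\cX(\xi)\ll1+h(t(\xi))\qquad\hbox{if $\xi\in\cX^\circ(\overline\Q)$ and $s(\xi)$ is torsion.}
\end{equation}

\medskip\noindent
{\it Specialization.} Let $\xi$ be a closed point of the generic fiber of $\cX^\circ$ at which $s$ has order $N$, and put $D=[k_0(\xi):\Q(t)]$. Its closure $\Xi$, in the projective closure of the graph of $t$, has dimension $e$ and is a component of the closure of $\{Ns=0\}$. By B\'ezout's inequality and (\ref{comp}), its degree is $\ll N^{2(n+e)}$. The set $\Xi\setminus\cX^\circ$ lies in a proper section of $\Xi$ by a hypersurface of bounded degree. So its image under $t$ lies in a hypersurface of degree $\ll N^{2(n+e)}$. Choose $\tau\in\Z^e$ outside this hypersurface, with $h(\tau)\ll\log2N$. (If $e=0$, there is nothing to choose.)

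Above a neighbourhood of $\tau$, $\Xi$ is proper and affine, hence finite of degree $D$ over a normal base. So it has a point $\xi'\in\cX^\circ$ above $\tau$, of degree $\le D$ over $\Q$. Since $A[N]$ is \'etale, $p(\xi')$ has the same order $N_A$ as $p(\xi)$. By (\ref{ht}) and the usual comparison of heights, $h_F(A_{\xi'})\ll h_\cX(\xi')\ll\log2N$. Now ({\bf T}) gives $N_A\ll(D\log2N)^{c(g)}$. Finally, $k_0(\xi)$ contains a root of unity of order $N/N_A$, so $N/N_A\ll D^2$. Thus $N\ll(D\log2N)^{c(g)+2}$, and Theorem 4 follows. \qed

\noindent
{\it AMS Classification} : 11G10, 11G50, 14K15, 14L10.

\noindent
{\it Key words} : commutative group schemes, relative Manin--Mumford, Ribet sections, universal vectorial extension, Betti map.

\end{document}
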